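\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}

\title{Fully dynamic approximate distance oracles on minor-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic data structure that approximates distances within the factor of $1+\eps$ in an
edge-weighted graph undergoing edge insertions and deletions, with subpolynomial query time and subpolynomial
amortized update time. It works in every proper minor-closed class, extending a result previously obtained for
planar graphs. We also show that for every $\eta>0$, polylogarithmic query time can be achieved with
amortized update time $O(n^\eta)$.
\end{abstract}

\section{Introduction}
We study data structures that represent a simple undirected graph $G$ on a fixed set of $n$ vertices,
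initially without edges, and support the following operations:
\begin{itemize}
\item \textsc{Insert}: Add an edge with a given length from $\{1,\ldots,W\}$.
\item \textsc{Delete}: Remove an edge.
\item \textsc{Distance}: Given vertices $u$ and $v$, return a number between $d_G(u,v)$ and $(1+\eps)d_G(u,v)$,
where $d_G$ is the distance in the current graph.
\end{itemize}
The first two operations are \emph{updates} and the last one is a \emph{query}. We ask for three properties:
\begin{itemize}
\item The answers are \textbf{arbitrarily precise}: any $\eps>0$ can be chosen at the start.
\item The data structure works \textbf{online}: nothing is known about the future operations.
\item The operations take \textbf{subpolynomial time}, that is, time $n^{o(1)}$ when $\eps$ is fixed and
$W$ is polynomial in $n$. The time for updates may be amortized.
\end{itemize}
A data structure with the first two properties is called a \emph{fully dynamic $(1+\eps)$-approximate distance
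oracle}.

The third property cannot be expected in general graphs. Under the online matrix-vector conjecture, any
approximation factor smaller than $5/3$ requires polynomial time per operation~\cite{HKNS15}, and the oracle
of~\cite{HLS24} with update time $O(n^\eta)$ has an approximation factor that grows as $\eta$ decreases.
Nor can we expect exact answers: even in planar graphs, they require time $n^{1/2-o(1)}$ per operation under the
all-pairs shortest paths conjecture~\cite{AD16}. Thus, we need both to allow an error and to restrict the graphs.

Planar graphs and, more generally, graphs excluding a fixed minor have received much attention in this respect.
\begin{itemize}
\item Static $(1+\eps)$-approximate oracles of near-linear size exist in all proper minor-closed
classes~\cite{AG06}.
\item In unweighted graphs, problems concerning distances up to a fixed bound can be handled with polylogarithmic
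update time, even in classes with bounded expansion~\cite{DT13,BNPZ26}.
\item In planar graphs, Klein and Subramanian~\cite{KS98} gave a dynamic $(1+\eps)$-approximate oracle with time
$\tilde O(n^{2/3})$ per operation. Abraham, Chechik and Gavoille~\cite{ACG12} reduced this to $\tilde O(n^{1/2})$.
\item The distances among a set of terminals in a planar graph can be approximated by a planar graph of size
near-linear in the number of terminals. This was shown by Chang, Krauthgamer and Tan~\cite{CKT22}, and it gives fast
oracles when the updates are known in advance. Chang and Conroy~\cite{CC25} proved that the small graph can be chosen
to be a minor of the original one, and that this static result holds in all proper minor-closed classes.
\end{itemize}
Each of these results lacks one of the features we want: it is static or offline, it only sees paths with few edges,
or it takes polynomial time. In planar graphs, all the requirements were met by making the construction
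of~\cite{CKT22} dynamic.

\begin{theorem}[Filtser, Goranci, Patel and Probst Gutenberg~\cite{FGPP24}]\label{thm-planar}
For every fixed $\eps>0$, planar graphs with polynomially bounded edge lengths admit a fully dynamic
$(1+\eps)$-approximate distance oracle with update and query time $n^{o(1)}$.
\end{theorem}

The construction of~\cite{CKT22} cuts a plane drawing open along shortest paths, and so it depends on planarity.
To the best of our knowledge, it has been open whether Theorem~\ref{thm-planar} holds for graphs excluding an
arbitrary fixed minor. We prove that it does. Our data structure is deterministic and uses neither drawings nor the
graph minor structure theorem.

\begin{theorem}\label{thm-main}
For every positive integer $h$, there exists a constant $C$ with the following property. Let $n\ge 2$ and $W\ge 1$ be
integers, let $0<\eps\le 1$, and let $\mu=\eps^{-1}\log_2(2nW)$. For every positive integer $\kappa\le\log_2 n$,
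there is a deterministic fully dynamic $(1+\eps)$-approximate distance oracle for $n$-vertex graphs that have edge
lengths in $\{1,\ldots,W\}$ and are $K_h$-minor-free at all times, with amortized update time
$n^{1/\kappa}\mu^{C\kappa}$ and worst-case query time $\mu^{C\kappa}$.
A walk whose length is the returned number can be listed in additional time $O(\kappa)$ per edge.
\end{theorem}

We assume that arithmetic on integers polynomial in $nW/\eps$ takes constant time. Only the current graph has to
exclude $K_h$; the union of the graphs over time is arbitrary. Since the oracle is deterministic, the updates may
depend on its earlier answers. Taking $\kappa$ close to $\sqrt{\log n/\log\log n}$ balances the two bounds.

\begin{corollary}
Suppose that $W=n^{O(1)}$ and $1/\eps=(\log n)^{O(1)}$. Every proper minor-closed class admits a deterministic fully
dynamic $(1+\eps)$-approximate distance oracle with query time and amortized update time
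$2^{O(\sqrt{\log n\log\log n})}$.
\end{corollary}

Taking $\kappa$ to be a large constant gives a trade-off that we have not seen stated even for planar graphs.

\begin{corollary}
Suppose that $W=n^{O(1)}$ and $1/\eps=(\log n)^{O(1)}$, and let $\eta>0$ be fixed. Every proper minor-closed class
admits a deterministic fully dynamic $(1+\eps)$-approximate distance oracle with polylogarithmic query time and
amortized update time $O(n^\eta)$.
\end{corollary}

Our query algorithm adapts an idea that Dvo\v{r}\'ak and Lahiri~\cite{DL21} used to design approximation schemes.
They represent the short distances in a sparse graph by an orientation of bounded outdegree, so that the distance
between $u$ and $v$ is found by comparing the few walks directed away from $u$ with those directed away from $v$.
To obtain it, they add a sparse system of shortcuts and then replace the shortcuts by paths of the original graph.
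This last step lets them keep using the structure of the original graph and see which distances survive a deletion.
Their outdegree bound grows quickly with the number of edges of the represented paths, so we cannot apply their
lemma, but our queries use a similar representation. We select a small set of terminals and direct each vertex to polylogarithmically
many of them. We join the terminals by shortcuts, each of which is a path of the graph. These paths intersect so
rarely that their union is a subdivision of a small graph. This graph is again $K_h$-minor-free and it changes slowly,
so we can repeat the construction on it. A query follows the arcs from $u$ and from $v$ through the resulting levels.

The main new ingredient is the choice of the terminals and shortcuts, described in Section~\ref{sec-paths}.
A shortcut is only needed for a shortest path that stays away from the terminals, relative to the distance to its
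own ends. When many shortcuts pass through one place, we put a new terminal there, and the new terminal
calls for further shortcuts. This process dies out quickly. If ``many'' means $\Delta$, then up to polylogarithmic
factors, each new terminal can be charged to $\Delta$ shortcuts, while a crossing inequality shows that there are only
$\sqrt{\Delta}$ shortcuts per terminal. The outcome is a version of the result of Chang and Conroy~\cite{CC25},
with a different proof, in which terminals can be added and edges deleted online.

Several other ingredients come from earlier work. The condition on the shortcuts imitates the one defining uniform
domains~\cite{MS79}, and the insertion of terminals resembles Delaunay refinement~\cite{Rup95}. The sampling proof of
the crossing inequality was used for paths in minor-free graphs by Biswal, Lee and Rao~\cite{BLR10}; we deal with
paths sharing an end by subdividing, as in~\cite{KL24}. Counting branch vertices through pairs of consistently chosen
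shortest paths follows~\cite{CE06}. The divisions in Section~\ref{sec-oracle} go back to Frederickson~\cite{Fre87},
and hierarchies of periodically rebuilt vertex sparsifiers are an established tool, see e.g.~\cite{CGHPS20}.

Let us close with the limitations of the result. The charging argument bounds only the total number of changes, and so
our update time is amortized. Moreover, each level multiplies the number of updates by a polylogarithmic factor.
We do not know whether the updates and the queries can both be performed in polylogarithmic time.

\section{Paths and terminals in minor-free graphs}\label{sec-paths}

From now on, graphs may have parallel edges but no loops, and the edge lengths are positive integers. We fix $h$, and
without loss of generality $h\ge 4$. In this section, the excluded minor is used only through the following bound.

\begin{lemma}[Kostochka~\cite{Kos84}, Thomason~\cite{Tho84}]\label{lemma-density}
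There exists a positive integer $c=O(h^2\sqrt{\log h})$ such that every simple graph $J$ with no $K_{h^2}$ minor has
at most $c|V(J)|$ edges.
\end{lemma}

We keep this meaning of $c$ throughout the paper. Let us first derive the crossing inequality.

\begin{lemma}\label{lemma-cross}
Let $F$ be a $K_h$-minor-free graph and let $T\subseteq V(F)$. Consider $m$ paths in $F$, each joining two distinct
vertices of $T$, and no two joining the same pair. Suppose that at most $x$ pairs of these paths have a common internal
vertex, and that each vertex is an internal vertex of at most $y$ of the paths. Then for $0<p\le 1$,
\[m\le c|T|/p+py|T|+p^2x.\]
\end{lemma}
\begin{proof}
Put each vertex of $T$ into a set $S$ independently with probability $p$. Keep the paths that have both ends in $S$
and no internal vertex in $S$. Then, for each pair of kept paths with four distinct ends and a common internal vertex,
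discard one of the two. The expected number of remaining paths is at least $p^2m-p^3y|T|-p^4x$.
View the remaining paths as the edges of a simple graph $J$ with vertex set $S$. Edges of $J$ with no common end
correspond to vertex-disjoint paths of $F$. It suffices to show that $J$ has no $K_{h^2}$ minor, since then the
expected number of its edges is at most $cp|T|$.

Suppose that $J$ has such a minor. Name its branch sets $B_i$ and $B_{ij}$, for $i,j\in\{1,\ldots,h\}$ with $i\neq j$.
For $i<j$, choose a path $Q_{ij}$ in $J$ from $B_i$ to $B_j$ whose internal vertices lie in $B_{ij}\cup B_{ji}$ and
include a vertex of each of these two sets. This path has at least three edges. Let $E_{ij}$ be the set of its edges
other than the first and the last one. Let $E_i$ consist of the edges of $J[B_i]$ and of the edges of the chosen paths
that are incident with $B_i$. Each of these edge sets forms a non-empty connected subgraph of $J$. Two of the
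subgraphs intersect exactly when one is formed by some $E_{ij}$ and the other by $E_i$ or $E_j$.

Let $F_i$ and $F_{ij}$ be the unions of the paths of $F$ corresponding to $E_i$ and $E_{ij}$, respectively. These graphs
are connected and intersect in the same pattern. The disjoint graphs $F_1$, \ldots, $F_h$, together with a minimal path
from $F_i$ to $F_j$ in each $F_{ij}$, give a $K_h$ minor in $F$. This is a contradiction.
\end{proof}

For the rest of this section, fix integers $k\ge 24$ and $\lambda\ge 1$, and let
\[s=2k\lambda,\qquad \Delta=(24cs^2)^2,\qquad \gamma=214\Delta^2s^3,\qquad \alpha=2^{18\lambda/k}.\]
Let $F_0$ be a $K_h$-minor-free graph in which every path has length less than $2^\lambda$. We maintain a
spanning subgraph $F$ of $F_0$ and a set $T$ of \emph{terminals}, starting with $F=F_0$ and $T=\emptyset$.
A \emph{request} either adds a specified vertex to $T$, or adds both ends of a specified edge to $T$ and then deletes
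this edge from $F$. Our algorithm will add further terminals, but none is ever removed.

Let $d_0$ denote the distance in $F_0$. Both ends of every deleted edge are terminals, so a shortest path in $F_0$
from a vertex $z$ to the set $T$ contains no deleted edge. Hence, at all times,
\begin{equation}\label{eq-near}
d_F(z,T)=d_0(z,T).
\end{equation}

Number the edges of $F_0$ as $e_1,e_2,\ldots$. Among the shortest paths $P$ between two vertices of $F$, the one that
minimizes $\sum_{e_i\in E(P)}2^i$ is called \emph{canonical}. It is unique, its subpaths are canonical, and it stays
canonical until one of its edges is deleted.

An internal vertex $z$ of a path $P$ splits $P$ into two subpaths. Let $\rho_P(z)$ be the smaller of their lengths.
The \emph{scale} of $z$ on $P$ is $\lfloor\log_2\rho_P(z)\rfloor\in\{0,\ldots,\lambda-1\}$. A path $P$ in $F$ with
distinct ends is \emph{clear} if it is canonical and each of its internal vertices $z$ satisfies
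\[d_0(z,T)>3\rho_P(z)/k.\]
In particular, no internal vertex of a clear path is a terminal. Clear paths suffice to approximate all distances to
the terminals.

\begin{lemma}\label{lemma-clear}
Let $v$ be a vertex and let $x\neq v$ be a terminal in the same component of $F$. Then $F$ contains a walk from $v$ to
$x$ of length at most $\alpha d_F(v,x)$ which is a concatenation of clear paths, each ending in a terminal.
\end{lemma}
\begin{proof}
Let $\delta=3/k\le 1/8$ and $d=d_F(v,x)$. By induction on $d$, we find such a walk of length at most $d^{1+6\delta}$.
This suffices, as $d^{6\delta}\le\alpha$.

Let $P$ be the canonical path from $v$ to $x$. If $P$ is clear, we are done. Otherwise, by~\eqref{eq-near}, there is an
internal vertex $z$ of $P$ and a terminal $w$ with $d_F(z,w)\le\delta\rho_P(z)$. Since $P$ is a shortest path,
$w\notin\{v,x\}$. Let $a=\rho_P(z)/d\le 1/2$. In some order, the distances $d_F(v,w)$ and $d_F(w,x)$ are at most
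$(1+\delta)ad$ and $(1-(1-\delta)a)d$. Both are smaller than $d$, so the induction hypothesis gives walks from $v$ to
$w$ and from $w$ to $x$. We have $(1+\delta)a\le 9/16<e^{-1/2}$ and $\frac{1+\delta}{1-\delta}\le e^{3\delta}$, and thus
\[((1+\delta)a)^{1+6\delta}\le(1+\delta)ae^{-3\delta}\le(1-\delta)a.\]
Moreover, $(1-(1-\delta)a)^{1+6\delta}\le 1-(1-\delta)a$. Therefore, the two walks have total length at most
$d^{1+6\delta}$.
\end{proof}

Let us now describe the algorithm. It maintains a set of paths of $F_0$ called \emph{links}, initially empty.
A link remains a link forever, even if it stops being clear or some of its edges are deleted.
Let $z$ be an internal vertex of a clear path $P$, and let $j$ be its scale on $P$. We say that $z$ is \emph{crowded}
if at least $\Delta$ links $Q$ have an internal vertex $z'$ of scale $j$ on $Q$ such that $d_0(z,z')\le 2^j/k$.
After each request, we apply the following rules as long as possible, using (R2) only when (R1) does not apply.
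\begin{itemize}
\item[(R1)] Choose a clear path $P$ that has both ends in $T$ and is not a link. If $P$ has a crowded vertex, then add
one such vertex to $T$. Otherwise, make $P$ a link.
\item[(R2)] Choose a vertex outside of $T$ that is joined by clear paths to at least $\Delta$ terminals, and add it
to $T$.
\end{itemize}
Each step adds a terminal or a link, so the process stops.

For the analysis, we cut the links into short parts. Divide the internal vertices of a link $P$ into two halves
according to which end is closer along $P$, breaking a tie arbitrarily. Two internal vertices belong to the same
\emph{segment} if they are in the same half, have the same scale $j$, and have the same value of
$\lfloor k\rho_P(z)/2^j\rfloor$. A segment of scale $j$ forms a subpath of $P$ of length less than $2^j/k$, possibly a
single vertex. Each link has at most $2k$ segments of each scale, and at most $s$ in total. Segments of different
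links are regarded as different. A \emph{crossing} is an unordered pair of segments that belong to different links and
have a common vertex.

\begin{lemma}\label{lemma-congestion}
At any time, each vertex is an internal vertex of at most $\Delta\lambda$ links. If there are $M$ links, then there are
at most $\Delta s^2M$ crossings.
\end{lemma}
\begin{proof}
Let $j$ be a scale and let $X$ be a set of vertices with pairwise $d_0$-distances at most $2^j/k$. At most $\Delta$
links have an internal vertex of scale $j$ in $X$. Indeed, if there were more, then the last of them would have had a
crowded vertex when it was made a link. Applying this to a single vertex and to all scales gives the first claim.

Consider a crossing $\{\sigma,\tau\}$, where the scale $j$ of $\tau$ is at least the scale of $\sigma$. There are at most
$sM$ choices for $\sigma$ and at most $\lambda$ choices for $j$. By the previous paragraph with $X=V(\sigma)$, there are
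at most $\Delta$ choices for the link containing $\tau$, and then at most $2k$ choices for $\tau$. The product of these
bounds is $\Delta s^2M$.
\end{proof}

The next lemma is the core of the argument. It bounds the number of terminals in terms of the number of links, and
vice versa.

\begin{lemma}\label{lemma-size}
After $t$ requests have been processed, the number $M$ of links is at most $9\Delta\lambda t$, and
$|T|\le 29s\lambda t$.
\end{lemma}
\begin{proof}
Let $N_1$ and $N_2$ be the numbers of terminals added by (R1) and (R2), respectively. Call a segment of scale $j$
\emph{exposed} if one of its vertices is at $d_0$-distance at most $2^j/k$ from $T$. An exposed segment stays exposed.
Suppose that (R1) adds to $T$ a crowded vertex $z$ of scale $j$ on a clear path $P$. At least $\Delta$ segments of
scale $j$ have a vertex at $d_0$-distance at most $2^j/k$ from $z$, and all of them are exposed after this step.
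None of them was exposed before it, as otherwise the triangle inequality would give
$d_0(z,T)\le 3\cdot 2^j/k\le 3\rho_P(z)/k$, and $P$ would not be clear. Hence, $N_1\le sM/\Delta$.

Suppose that (R2) adds a vertex $v$ to $T$, and consider $\Delta$ clear paths from $v$ to terminals. They are not links,
since $v$ was not a terminal. They remain clear by~\eqref{eq-near}, since each internal vertex $z$ of such a path $P$
satisfies $d_F(z,v)\ge\rho_P(z)$. The rule (R1) is now applied exhaustively, before any further request or use of (R2).
During this period, either (R1) adds a terminal, or all these $\Delta$ paths become links. It follows that
$N_2\le N_1+M/\Delta$. The requests themselves add at most $2t$ terminals, and so
\begin{equation}\label{eq-terminals}
|T|\le 2t+3sM/\Delta.
\end{equation}

A link containing an edge $e$ either consists of $e$ alone, or has an end of $e$ as an internal vertex. By
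Lemma~\ref{lemma-congestion}, there are at most $2\Delta\lambda+1\le 3\Delta\lambda$ such links. Therefore, at least
$M-3\Delta\lambda t$ links contain no deleted edge. These links are canonical in the current graph $F$, so no two of them
join the same pair of terminals. Apply Lemma~\ref{lemma-cross} to them with $x=\Delta s^2M$, $y=\Delta\lambda$ and
$p=1/(2s\sqrt{\Delta})$. We get
\[M-3\Delta\lambda t\le 2cs\sqrt{\Delta}\,|T|+\frac{\lambda\sqrt{\Delta}}{2s}|T|+\frac{M}{4}
\le 3cs\sqrt{\Delta}\,|T|+\frac{M}{4}.\]
Rearranging and using~\eqref{eq-terminals},
\[M\le 4\Delta\lambda t+4cs\sqrt{\Delta}\,|T|\le 4\Delta\lambda t+8cs\sqrt{\Delta}\,t+\frac{12cs^2}{\sqrt{\Delta}}M.\]
The last term equals $M/2$ by the choice of $\Delta$. Hence, $M\le 8\Delta\lambda t+16cs\sqrt{\Delta}\,t\le 9\Delta\lambda t$.
The bound on $|T|$ now follows from~\eqref{eq-terminals}.
\end{proof}

A graph $R$ is a \emph{reduction} of a graph $F$ if $V(R)\subseteq V(F)$ and each edge of $R$ is represented by a path
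of $F$ with the same ends and the same length, where the paths are edge-disjoint and no internal vertex of one of them
lies on another. Thus, $F$ contains a subdivision of $R$, apart from the isolated vertices of $R$. In particular,
$d_R(u,v)\ge d_F(u,v)$ for all $u,v\in V(R)$, each path of $R$ has the same length as some path of $F$, and $R$ is
$K_h$-minor-free if $F$ is. The following lemma summarizes what we need from this section.

\begin{lemma}\label{lemma-piece}
Suppose that $F_0$ has at most $r$ edges, where $r\ge 2$, and no isolated vertices. With time $(r\lambda)^{O(1)}$ for
the initialization and for each request, we can deterministically maintain the set $T$, a reduction $R$ of $F$ with
$T\subseteq V(R)$, and sets $N^+(v)\subseteq T$ for $v\in V(F)$, so that the following claims hold.
\begin{itemize}
\item[(a)] We have $|N^+(v)|\le\Delta$ for every vertex $v$, and $N^+(v)=\{v\}$ if $v\in T$.
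\item[(b)] For every vertex $v$ and every terminal $x$ in the same component of $F$, there exists $a\in N^+(v)$ such that
$d_F(v,a)+d_R(a,x)\le\alpha d_F(v,x)$.
\item[(c)] For every $t$, the first $t$ requests cause at most $\gamma t$ insertions and deletions of edges of $R$.
\end{itemize}
\end{lemma}
\begin{proof}
We run the algorithm described above. The graph $F$ has at most $2r$ vertices and goes through at most $r+1$ versions.
Each link is canonical in one of them, so there are $O(r^3)$ links. Hence, the rules can be implemented by brute force
in the stated time. For $v\notin T$, let $N^+(v)$ be the set of terminals joined to $v$ by a clear path, and for
$v\in T$, let $N^+(v)=\{v\}$. Since (R2) does not apply, (a) holds.

Let $H$ be the subgraph of $F$ formed by the terminals, the vertices of the links, and the edges of the links that have
not been deleted. We maintain $R$ so that $T\subseteq V(R)$ and $H$ is a subdivision of $R$ with the corresponding
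lengths. Since (R1) does not apply, $H$ contains all clear paths between terminals. Thus, if $v\in T$, then the whole
walk from Lemma~\ref{lemma-clear} lies in $H$ (the case $v=x$ is trivial). If $v\notin T$, then the first clear path of
this walk ends in a vertex $a\in N^+(v)$ and the rest lies in $H$. This proves (b).

It remains to describe and count the changes of $R$. Any vertex can be made a vertex of $R$ by at most three changes:
if it subdivides an edge of $R$, then we replace this edge by two edges. We do this for each new terminal. When an edge
of $H$ is deleted from $F$, its ends are terminals, so it represents an edge of $R$ by itself, and we delete this edge.
Finally, suppose that a path $P$ is being made a link. The intersection $P\cap H$ is a disjoint union of subpaths of $P$
and it contains both ends of $P$. Call the subpaths of $P$ between its consecutive components \emph{ears}. For each ear,
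we make both of its ends vertices of $R$ and insert an edge representing it. This takes at most seven changes per ear.

We claim that the number of ears is at most one plus the number of crossings between $P$ and the earlier links.
Consider a component of $P\cap H$ that contains neither end of $P$. Its vertices are not terminals, as $P$ is clear, so
they are internal vertices of earlier links. Hence, the component contains a common vertex of a segment $\sigma$ of $P$
and a segment $\tau$ of an earlier link. It suffices to show that any two common vertices $y$ and $z$ of $\sigma$ and
$\tau$ lie in the same component of $P\cap H$, since then different components give different crossings.

Let $j$ be the scale of $\sigma$, and let $\sigma'$ and $\tau'$ be the subpaths of $\sigma$ and $\tau$ between $y$ and
$z$. The path $\tau'$ was canonical in a supergraph of the current graph $F$. So its length is at most that of
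$\sigma'$, which is less than $2^j/k$. As $P$ is clear, $d_0(y,T)>3\cdot2^j/k$. Consequently, $\tau'$ contains no
terminal, and thus no deleted edge. Hence, $\tau'$ is contained in $H$ and is still canonical, which implies
$\tau'=\sigma'$. This proves the claim.

By Lemma~\ref{lemma-congestion}, the $M$ links created during the first $t$ requests have at most
$M+\Delta s^2M\le2\Delta s^2M$ ears in total. By Lemma~\ref{lemma-size}, the number of changes of $R$ is at most
\[3|T|+t+14\Delta s^2M\le(87s\lambda+1+126\Delta^2s^2\lambda)t\le\gamma t.\qedhere\]
\end{proof}

\section{Distance oracles}\label{sec-oracle}

The algorithm from Lemma~\ref{lemma-piece} makes few changes, but it takes polynomial time to find them. We therefore
apply it only to small pieces of the graph, which we obtain from the following separator theorem. In this section, the
constant factors in the $O$-notation may depend on $h$.

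\begin{lemma}[Reed and Wood~\cite{RW09}]\label{lemma-sep}
Given a simple $K_h$-minor-free graph with $N$ vertices and non-negative vertex weights, we can deterministically find in
time $O(N)$ sets $A$ and $B$ covering its vertices such that $|A\cap B|=O(N^{2/3})$, no edge joins $A\setminus B$ to
$B\setminus A$, and each of $A\setminus B$ and $B\setminus A$ has at most $2/3$ of the total weight.
\end{lemma}

An \emph{$r$-division} of a graph is a partition of its edges into subgraphs without isolated vertices, called
\emph{pieces}, each with at most $r$ edges. A \emph{boundary vertex} is one that belongs to at least two pieces. The
\emph{cost} of the division is the number of pairs consisting of a piece and a boundary vertex contained in it.
The next lemma is standard; we include a proof since our graphs may have parallel edges and large degrees.

\begin{lemma}\label{lemma-division}
There exists a positive integer $c'$, depending only on $h$, such that for every positive integer $r$, a
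$K_h$-minor-free graph given by a list of $m$ edges has an $r$-division of cost at most $c'm/r^{1/3}$. It can be found
in time $O(m\log^2(m+1))$.
\end{lemma}
\begin{proof}
If $m>r$, then discard the isolated vertices and subdivide each edge once. The resulting graph is simple and, as
$h\ge4$, it is $K_h$-minor-free. Give weight $1$ to the subdividing vertices and $0$ to the others, and apply
Lemma~\ref{lemma-sep}. Put the edges whose subdividing vertices lie in $A\setminus B$ into one part and those whose
subdividing vertices lie in $B\setminus A$ into another. Distribute the remaining edges so that each part has at most
$2m/3$ edges. A vertex shared by the two parts belongs to $A\cap B$ or is an end of one of these remaining edges, so
$O(m^{2/3})$ vertices are shared. We recursively split each part with more than $r$ edges in the same way.

For $j\ge0$, the edge sets arising in the recursion whose size is greater than $r(3/2)^j$ and at most $r(3/2)^{j+1}$ are
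pairwise disjoint. Their splits thus share $O\bigl(m/(r(3/2)^j)^{1/3}\bigr)$ vertices in total, and the sum over $j$ is
$O(m/r^{1/3})$. A vertex that belongs to $p\ge 2$ pieces is shared in $p-1\ge p/2$ splits, which gives the bound on the
cost. The time bound holds since the recursion has logarithmic depth.
\end{proof}

Next, let us describe one level of the oracle. It receives updates to a graph $G$ with vertex set $V$ and maintains
a graph $G'$ with the same vertex set. It works in \emph{phases}. At the start of a phase, $G$ is required to be
$K_h$-minor-free, with all paths of length less than $2^\lambda$. We find an $r$-division of $G$ using
Lemma~\ref{lemma-division}, start the algorithm from Lemma~\ref{lemma-piece} on each piece, and request that all boundary
vertices of the piece become its terminals. The edges inserted later in the phase are called \emph{new} and belong to no
piece. The updates are handled as follows.
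\begin{itemize}
\item When an edge is inserted, each of its ends that belongs to exactly one piece is requested to become a terminal of
this piece.
\item When an edge of a piece is deleted, we make the corresponding request in this piece. The deletion of a new edge
requires no request.
\end{itemize}
Thus, each update causes at most two requests. The graph $G'$ consists of the new edges currently present in $G$ and of
the edges of the reductions of all pieces.

A vertex is \emph{inner} if it belongs to a piece and is not a terminal of this piece. An inner vertex belongs to no other
piece and is not incident with a new edge, while any other vertex is a terminal of every piece that contains it. The
internal vertices of the paths representing the edges of the reductions are inner, and so $G'$ is a reduction of $G$.

For an inner vertex $v$ of a piece $F$, let $N^+(v)$ be the set from Lemma~\ref{lemma-piece}, and let
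$\ell(v,a)=d_F(v,a)$ for $a\in N^+(v)$. For any other vertex $v\in V$, let $N^+(v)=\{v\}$ and $\ell(v,v)=0$.
Let $D(u,v)=d_F(u,v)$ if $u$ and $v$ are inner vertices of the same piece $F$, and $D(u,v)=\infty$ otherwise.
Here, $F$ always means the piece without its deleted edges. After each request, we recompute and store all distances and
canonical paths in the affected piece, again in time $(r\lambda)^{O(1)}$.

\begin{lemma}\label{lemma-level}
For all $u,v\in V$, the number
\[\min\Bigl(D(u,v),\ \min_{u'\in N^+(u),\,v'\in N^+(v)}\bigl(\ell(u,u')+d_{G'}(u',v')+\ell(v,v')\bigr)\Bigr)\]
lies between $d_G(u,v)$ and $\alpha d_G(u,v)$.
\end{lemma}
\begin{proof}
Each finite term of the minimum is the length of a walk from $u$ to $v$ in $G$, which gives the lower bound. For the
upper bound, we can assume that $G$ contains a shortest path $P$ from $u$ to $v$. If all vertices of $P$ are inner, then
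$P$ lies in one piece and $D(u,v)=d_G(u,v)$.

Otherwise, let $x_1,\ldots,x_p$ be the vertices of $P$ that are not inner, in order from $u$ to $v$. The subpath between
$x_i$ and $x_{i+1}$ is either a new edge, or a path in one piece joining two of its terminals. In both cases
$d_{G'}(x_i,x_{i+1})\le\alpha d_G(x_i,x_{i+1})$, in the latter one by parts (a) and (b) of Lemma~\ref{lemma-piece}.
Furthermore, there exists $u'\in N^+(u)$ such that $\ell(u,u')+d_{G'}(u',x_1)\le\alpha d_G(u,x_1)$. This is trivial if
$u=x_1$. Otherwise it follows from Lemma~\ref{lemma-piece}(b), since the subpath from $u$ to $x_1$ lies in the piece
containing $u$. Symmetrically, there exists $v'\in N^+(v)$ such that $\ell(v,v')+d_{G'}(v',x_p)\le\alpha d_G(v,x_p)$.
The upper bound follows by summing these inequalities and using the triangle inequality in $G'$.
\end{proof}

It remains to stack the levels and decide when the phases end.

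\begin{proof}[Proof of Theorem~\ref{thm-main}]
Let $L=C_0\kappa$, where $C_0$ is an absolute integer constant specified below, and let
\[\lambda=\lceil\log_2(nW)\rceil,\qquad k=\lceil 24\lambda L/\eps\rceil.\]
Let $\Delta$, $\gamma$ and $\alpha$ be as in Section~\ref{sec-paths}. Then $\alpha^L\le2^\eps\le1+\eps$, and since
$L=O(\log n)$, both $\Delta$ and $\gamma$ are at most $\mu^{O(1)}$. Furthermore, let
\[b=\lceil(cn)^{1/L}\rceil,\qquad r=(2c'\gamma b)^3,\qquad m_i=b^{L-i}\quad\text{for $i=0,\ldots,L$}.\]

We maintain graphs $G_0=G,G_1,\ldots,G_L$ with vertex set $V=V(G)$, where $G_{i+1}=G_i'$ is produced by level $i$.
Only the vertices that belong to a piece or are incident with an edge are stored, in balanced search trees. Initially,
all the graphs are edgeless and each level is in its first phase, with no pieces. An update of $G$ is processed level
by level. Level $i$ receives the list of all resulting updates of $G_i$. If the number of updates received in its
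current phase, including this list, is at most $m_{i+1}/(6\gamma)$, then it handles them one by one as described above.
Otherwise, it \emph{restarts}: it applies the whole list to $G_i$, deletes all edges of $G_{i+1}$, and starts a new
phase. In either case, the resulting updates of $G_{i+1}$ form the list for the next level. Once its list has been
applied, each $G_{i+1}$ is a reduction of $G_i$. By induction, all the graphs are then $K_h$-minor-free and their paths
have length at most $(n-1)W<2^\lambda$, as required at the start of a phase.

We claim that $G_i$ has at most $m_i$ edges whenever its list has been applied. For $i=0$, this follows from
Lemma~\ref{lemma-density}. Suppose that it holds for some $i<L$. A phase of level $i$ then starts with at most
$c'm_i/r^{1/3}=m_{i+1}/(2\gamma)$ requests. Suppose that $t\le m_{i+1}/(6\gamma)$ updates have been handled in the phase.
By Lemma~\ref{lemma-piece}(c), the number of edge insertions and deletions that have produced $G_{i+1}$ from the
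edgeless graph is at most
\begin{equation}\label{eq-phase}
\gamma\Bigl(\frac{m_{i+1}}{2\gamma}+2t\Bigr)+t\le\frac{m_{i+1}}{2}+3\gamma t\le m_{i+1}.
\end{equation}
This proves the claim. In particular, $G_L$ has at most one edge.

Let us bound the update time. Let $U_i$ be the total number of updates of $G_i$ so far. Level $i$ has restarted at most
$6\gamma U_i/m_{i+1}$ times. Each restart deletes at most $m_{i+1}$ edges of $G_{i+1}$. We also charge to it the term
$m_{i+1}/2$ of~\eqref{eq-phase} for the phase that it begins; this term is not needed in the first phase, which has no
pieces. Hence,
\[U_{i+1}\le3\gamma U_i+\frac32m_{i+1}\cdot\frac{6\gamma U_i}{m_{i+1}}=12\gamma U_i.\]
An update handled within a phase takes time $(r\lambda)^{O(1)}$. Apart from applying the list, a restart takes time
$m_i(r\lambda)^{O(1)}$, which amounts to $6\gamma b(r\lambda)^{O(1)}$ per update of $G_i$. Since $\lambda\le\gamma$, the
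total time spent on level $i$ is $O((\gamma b)^{C_0}U_i)$ for an absolute constant $C_0$, and this is the constant we
use in the definition of $L$. As $b^{C_0}=O(n^{1/\kappa})$, the total time over all levels is
\[O\bigl(L(12\gamma)^L(\gamma b)^{C_0}U_0\bigr)\le n^{1/\kappa}\mu^{O(\kappa)}U_0.\]

Finally, let us describe the queries. For $i<L$, let $N_i^+$, $\ell_i$ and $D_i$ be the data of level $i$, and let
$D_L=d_{G_L}$. Consider the directed graph on $V\times\{0,\ldots,L\}$ that has an arc of length $\ell_i(v,a)$ from
$(v,i)$ to $(a,i+1)$ for each $i<L$ and $a\in N_i^+(v)$. Its maximum outdegree is at most $\Delta$. Given $u$ and $v$, we
go through all pairs of directed paths that start in $(u,0)$ and $(v,0)$ and end in vertices $(u',i)$ and $(v',i)$ of a
common level. For each pair, we add $D_i(u',v')$ to the lengths of the two paths, and we return the smallest sum.
There are $O(\Delta^{2L})$ pairs, so this takes time $\mu^{O(\kappa)}$.

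The returned number is $E_0(u,v)$, where $E_L=D_L$ and for $i<L$,
\[E_i(u,v)=\min\Bigl(D_i(u,v),\ \min_{u'\in N_i^+(u),\,v'\in N_i^+(v)}
\bigl(\ell_i(u,u')+E_{i+1}(u',v')+\ell_i(v,v')\bigr)\Bigr).\]
By Lemma~\ref{lemma-level} and downward induction on $i$, we have
$d_{G_i}(u,v)\le E_i(u,v)\le\alpha^{L-i}d_{G_i}(u,v)$ for all $u,v\in V$. Thus, the answer lies between $d_G(u,v)$ and
$(1+\eps)d_G(u,v)$.

Each arc leaving level $i$ and each finite value of $D_i$ corresponds to a stored path of $G_i$, possibly with no edges.
Each edge of $G_{i+1}$ is stored with the path of $G_i$ that represents it, which has at least one edge. Expanding these
paths recursively, we list a walk in $G$ of the returned length in time $O(L)=O(\kappa)$ per edge.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AD16} A.~Abboud and S.~Dahlgaard. Popular conjectures as a barrier for dynamic planar graph algorithms.
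In \emph{FOCS}, 2016.
\bibitem{ACG12} I.~Abraham, S.~Chechik and C.~Gavoille. Fully dynamic approximate distance oracles for planar graphs
via forbidden-set distance labels. In \emph{STOC}, 2012.
\bibitem{AG06} I.~Abraham and C.~Gavoille. Object location using path separators. In \emph{PODC}, 2006.
\bibitem{BLR10} P.~Biswal, J.~R. Lee and S.~Rao. Eigenvalue bounds, spectral partitioning, and metrical deformations
via flows. \emph{J. ACM} 57, 2010.
\bibitem{BNPZ26} B.~Bosek, W.~Nadara, M.~Pilipczuk and A.~Zych-Pawlewicz. Dynamic domination and independence in
sparse graphs. arXiv:2607.22384, 2026.
\bibitem{CC25} H.-C. Chang and J.~Conroy. Distance approximating minors for planar and minor-free graphs.
In \emph{FOCS}, 2025.
\bibitem{CKT22} H.-C. Chang, R.~Krauthgamer and Z.~Tan. Almost-linear $\eps$-emulators for planar graphs.
In \emph{STOC}, 2022.
\bibitem{CGHPS20} L.~Chen, G.~Goranci, M.~Henzinger, R.~Peng and T.~Saranurak. Fast dynamic cuts, distances and
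effective resistances via vertex sparsifiers. In \emph{FOCS}, 2020.
\bibitem{CE06} D.~Coppersmith and M.~Elkin. Sparse sourcewise and pairwise distance preservers.
\emph{SIAM J. Discrete Math.} 20, 2006.
\bibitem{DL21} Z.~Dvo\v{r}\'ak and A.~Lahiri. Approximation schemes for bounded distance problems on fractionally
treewidth-fragile graphs. arXiv:2105.01780, 2021.
\bibitem{DT13} Z.~Dvo\v{r}\'ak and V.~T\r{u}ma. A dynamic data structure for counting subgraphs in sparse graphs.
In \emph{WADS}, 2013.
\bibitem{FGPP24} A.~Filtser, G.~Goranci, N.~Patel and M.~Probst Gutenberg. Near-optimal $(1+\eps)$-approximate
fully-dynamic all-pairs shortest paths in planar graphs. In \emph{FOCS}, 2024.
\bibitem{Fre87} G.~N. Frederickson. Fast algorithms for shortest paths in planar graphs, with applications.
\emph{SIAM J. Comput.} 16, 1987.
\bibitem{HLS24} B.~Haeupler, Y.~Long and T.~Saranurak. Dynamic deterministic constant-approximate distance oracles
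with $n^\eps$ worst-case update time. In \emph{FOCS}, 2024.
\bibitem{HKNS15} M.~Henzinger, S.~Krinninger, D.~Nanongkai and T.~Saranurak. Unifying and strengthening hardness for
dynamic problems via the online matrix-vector multiplication conjecture. In \emph{STOC}, 2015.
\bibitem{KS98} P.~N. Klein and S.~Subramanian. A fully dynamic approximation scheme for shortest paths in planar
graphs. \emph{Algorithmica} 22, 1998.
\bibitem{KL24} T.~Korhonen and D.~Lokshtanov. Induced-minor-free graphs: separators, subexponential algorithms, and
improved hardness results. In \emph{SODA}, 2024.
\bibitem{Kos84} A.~V. Kostochka. Lower bound of the Hadwiger number of graphs by their average degree.
\emph{Combinatorica} 4, 1984.
\bibitem{MS79} O.~Martio and J.~Sarvas. Injectivity theorems in plane and space.
\emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} 4, 1979.
\bibitem{RW09} B.~Reed and D.~R. Wood. A linear-time algorithm to find a separator in a graph excluding a minor.
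\emph{ACM Trans. Algorithms} 5, 2009.
\bibitem{Rup95} J.~Ruppert. A Delaunay refinement algorithm for quality 2-dimensional mesh generation.
\emph{J. Algorithms} 18, 1995.
\bibitem{Tho84} A.~Thomason. An extremal function for contractions of graphs.
\emph{Math. Proc. Cambridge Philos. Soc.} 95, 1984.
\end{thebibliography}

\end{document}
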